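\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\hfill\rule{5pt}{5pt}\medskip}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\1}{\mathbf 1}
\newcommand{\cM}{{\cal M}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cV}{{\cal V}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\begin{center}
{\LARGE\bf On Global Controllability in Small Time for the Nonlinear Schr\"odinger Equation on an Interval and on a Star Graph\par}
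\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We solve the open problem of global exact controllability in small time for the one-dimensional cubic nonlinear Schr\"odinger equation. For both signs of the nonlinearity, any $L^2$ state on a circle or an interval can be steered to any other, in any prescribed time, by a force supported in any prescribed open set. For states of finite energy on an interval, one boundary control is enough. In the focusing case, the boundary result extends to a star graph controlled at its outer ends, with an arbitrary self-adjoint vertex condition. The controls are obtained from Riemann-Hilbert problems, following Caudrelier's matrix formulation of the unified transform on a star graph.
\end{abstract}

\section{Introduction}

A basic question about a wave equation is whether one can drive it from a given state to another by acting on a small part of the domain. For the linear Schr\"odinger equation in one dimension, this can be done in an arbitrarily short time. It is natural to ask the same of the cubic nonlinear Schr\"odinger (NLS) equation
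\be\label{NLS}
i\partial_tq+\partial_x^2q-2g|q|^2q=0\,,
\ee
which is focusing for $g=-1$ and defocusing for $g=1$. The survey \cite{L2} is an introduction to the subject.

The first answers were local. Small states can be joined in any time by perturbing the linear theory \cite{RZ1}. The next step was to reach large states by damping the solution until it is small \cite{DGL,L1}, at the price of a control time which depends on the size of the data. Whether large states can be joined in a short time has, to our knowledge, remained open for both signs (see the discussions in \cite{L2,CXZ}). The difficulty is that a fast control must be large, so that the nonlinearity cannot be treated as a perturbation.

In this paper we show that the answer is positive. Our starting point is the idea of Caudrelier \cite{C} that NLS on a star graph is a single problem for diagonal matrices. Its Lax pair does not see the vertex condition, which is only a constraint on the boundary values. In the initial-boundary value problem, one must then find the unknown boundary values from the global relation of the Fokas method \cite{F}, and this is hard unless the conditions are linearizable. In a control problem the outer ends are free, and we may instead \emph{choose} the values at the vertex and reconstruct the solution from them.

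\paragraph{Summary of the results:} Theorems \ref{internal} and \ref{boundary} give global exact controllability in any time, with internal and with boundary controls. They rest on two constructions. Proposition \ref{sideways} shows that, for $g=-1$, compactly supported Gevrey data at the vertex generate a solution on edges of any length, however large the data are. Proposition \ref{fast} shows that, for $g=1$, a suitable burst of radiation makes a solution go through an arbitrarily long stretch of its own evolution in an arbitrarily short time.

\medskip
Section \ref{problem} states the problem and the theorems. Section \ref{mapping} introduces the matrix formulation. The focusing and defocusing cases of boundary control are treated in Sections \ref{focusing} and \ref{defocusing}, and internal control in Section \ref{inside}. Section \ref{compare} compares our results and methods with earlier ones. Three lemmas of a classical type are proved in the appendices.

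\section{The Problem to Solve}\label{problem}

Let $\Omega$ be a circle, or a bounded interval with Dirichlet conditions at both ends or Neumann conditions at both ends. Functions on the interval are identified with odd, respectively even, functions on a circle of twice the length. For $u_0\in L^2(\Omega)$ and $f\in L^2(\Omega\times(0,T))$, the problem
\be\label{forced}
i\partial_tu+\partial_x^2u-2g|u|^2u=f\,,\qquad u(0)=u_0\,,
\ee
has a unique solution in $C([0,T];L^2)\cap L^4(\Omega\times(0,T))$, which depends smoothly on $(u_0,f)$ \cite{B,L1}.

\begin{theorem}\label{internal}
Let $g=\pm1$, $T>0$, and let $\omega\subset\Omega$ be open and nonempty. For all $u_0,u_1\in L^2(\Omega)$ there is $f\in L^2(\Omega\times(0,T))$, supported in $\omega\times[0,T]$, such that the solution of \eqref{forced} satisfies $u(T)=u_1$.
\end{theorem}

We deduce this from a result on boundary control. Consider a star graph with $N\ge1$ edges $(0,L_\alpha)$ joined at $x=0$. Each component of $q=(q^1,\dots,q^N)$ obeys \eqref{NLS}, and $|q|^2q$ is understood componentwise. At the vertex we impose
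\be\label{vertex}
(\1-\Pi)\,q(0,t)=0\,,\qquad \Pi\,\partial_xq(0,t)=\Lambda\,q(0,t)\,,
\ee
where $\Pi$ is an orthogonal projection in $\CC^N$ and $\Lambda=\Pi\Lambda\Pi$ is Hermitian. Every self-adjoint vertex condition has this form \cite{BK}. The controls are the values $q^\alpha(L_\alpha,t)$.

Let $\cE$ be the space of $q\in\bigoplus_\alpha H^1(0,L_\alpha)$ with $(\1-\Pi)q(0)=0$. A \emph{trajectory} is a function $q\in C([0,T];\cE)$ such that
\be\label{weak}
i\frac{d}{dt}\langle q,\psi\rangle=\langle\partial_xq,\partial_x\psi\rangle+\Lambda q(0,t)\cdot\overline{\psi(0)}+2g\langle|q|^2q,\psi\rangle
\ee
for all $\psi\in\cE$ vanishing at the outer ends, where $\langle\cdot,\cdot\rangle$ is the $L^2$ product. A trajectory is determined by its initial state and its controls, by Gronwall's inequality for the $L^2$ norm of a difference. So it is enough to produce the trajectory.

\begin{theorem}\label{boundary}
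Assume one of the following:
\begin{itemize}
\item[(i)] $g=-1$, and $N$, $\Pi$, $\Lambda$ are arbitrary;
\item[(ii)] $g=1$, and either $N=1$ with the Dirichlet or Neumann condition, or $N=2$ with the transparent condition $q^1=q^2$, $\partial_xq^1+\partial_xq^2=0$.
\end{itemize}
Then for all $T>0$ and $q_0,q_1\in\cE$ there is a trajectory with $q(\cdot,0)=q_0$ and $q(\cdot,T)=q_1$.
\end{theorem}

The case $N=1$ is an interval controlled at one end, and the transparent case is an interval controlled at both ends.

Trajectories can be concatenated. Moreover, $\overline{q(x,T-t)}$ is a trajectory for the vertex condition $(\overline\Pi,\overline\Lambda)$, which is in the same class. It is therefore sufficient to prove Theorem \ref{boundary} for $q_1=0$.

\section{Mapping the Problem to a Matrix Problem at the Vertex}\label{mapping}

Following \cite{C}, put $Q={\rm diag}(q^1,\dots,q^N)$ and
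\be\label{WP}
\Sigma_3=\mat{\1}{0}{0}{-\1},\quad W=\mat{0}{Q}{g\overline Q}{0},\quad
P=\mat{-igQ\overline Q}{2kQ+i\partial_xQ}{g(2k\overline Q-i\partial_x\overline Q)}{igQ\overline Q}.
\ee
NLS holds on all edges if and only if the equations
\be\label{Lax}
\partial_x\mu+ik[\Sigma_3,\mu]=W\mu\,,\qquad\partial_t\mu+2ik^2[\Sigma_3,\mu]=P\mu
\ee
are compatible. The coefficients belong to the algebra $\cM_d$ of matrices made of four diagonal $N\times N$ blocks, and so do the normalised fundamental solutions \cite{C}. This algebra is a product of $N$ copies of the $2\times2$ matrices, so estimates and solvability can be checked edge by edge. We write $\phi=kx+2k^2t$ and $F^*(k)=\overline{F(\bar k)}$.

The edges are coupled only through \eqref{vertex}, which is a linear constraint on
\[
H_0(t)=Q(0,t)\,,\qquad H_1(t)=\partial_xQ(0,t)\,.
\]
In particular, \emph{it is preserved when $H_0$ and $H_1$ are multiplied by a common scalar function of $t$}. We will use this to switch off the solution at the vertex. Two preliminary facts are needed. The first one, proved in Appendix \ref{AppA}, implies that $H_0$ and $H_1$ determine the solution locally in time.

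\begin{lemma}\label{UC}
Let $z\in C((t_1,t_2);H^1(-\infty,L))$ vanish for $x<0$, and suppose that $i\partial_tz+\partial_x^2z$ is a function bounded in modulus by $C|z|$. Then $z=0$.
\end{lemma}

The second one is that the vertex data can be made analytic.

\begin{lemma}\label{analytic}
For $q_0\in\cE$ and all small $\tau>0$, there is a trajectory on $[0,\tau]$ starting at $q_0$ which, for $0<t<\tau$, is a classical solution of \eqref{NLS}, \eqref{vertex} with $H_0$ and $H_1$ real analytic.
\end{lemma}
\prf
Extend $q_0$ to a compactly supported $H^1$ function on the star with infinite edges. Let $q$ be the local solution on this graph, continuous in time with values in the energy space (see \cite[Chapter 3]{Caz} and \cite{GI}).

For a $\CC^N$-valued function $p$ on $\RR^+$, let $p^\sharp$ be its extension to $\RR$ by $p^\sharp(-x)=(2\Pi-\1)p(x)$. Then \eqref{weak} gives, in the sense of distributions,
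\be\label{unfold}
(i\partial_t+\partial_x^2)q^\sharp={\cal N}(q)\,,\qquad{\cal N}(q)=2g(|q|^2q)^\sharp+2\delta(x)\Lambda q(0,t)\,.
\ee
For $-1<\kappa<1$ and $0\le t\le\tau\le\frac12$, with $2\tau$ smaller than the existence time, set
\[
q_\kappa(x,t)=(1+\kappa t)^{-1/2}\,e^{\frac{i\kappa x^2}{4(1+\kappa t)}}\,q\Big(\frac{x}{1+\kappa t},\frac{t}{1+\kappa t}\Big)\,.
\]
This pseudo-conformal transform satisfies \eqref{unfold} with ${\cal N}$ divided by $1+\kappa t$. It is therefore a fixed point of
\be\label{fixed}
p\mapsto\Big[e^{it\partial_x^2}(e^{i\kappa x^2/4}q_0^\sharp)-i\int_0^te^{i(t-s)\partial_x^2}\frac{{\cal N}(p(s))}{1+\kappa s}\,ds\Big]_{x\ge0}
\ee
in the real Banach space $X=C_b([0,\infty)\times[0,\tau])\cap L^\infty(0,\tau;L^2)$.

The first term is analytic in $\kappa$ with values in $X$, because $q_0^\sharp\in H^1(\RR)$ has compact support. The kernel of $e^{it\partial_x^2}$ is bounded by $|t|^{-1/2}$, so the integral is at most $C\tau^{1/2}(\|p\|_X^3+\|p\|_X)$ pointwise. In $L^2$, its cubic part is at most $C\tau\|p\|_X^3$. The squared $L^2$ norm of its $\delta$ part is at most $C\|p\|_X^2\int_0^\tau\!\int_0^\tau|s-s'|^{-1/2}ds\,ds'$. The same bounds apply to differences.

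Hence, for small $\tau$ and uniformly in $\kappa$, \eqref{fixed} is a contraction of a ball containing all the $q_\kappa$. It is real analytic in $(\kappa,p)$. By the implicit function theorem, $\kappa\mapsto q_\kappa\in X$ is real analytic.

Now let $w(y,t)=t^{1/2}e^{-ity^2/4}q(ty,t)$. For $t$ near any $t_0\in(0,\tau)$,
\[
w(y,t)=t_0^{1/2}e^{-it_0y^2/4}q_\kappa(t_0y,t_0)\,,\qquad\kappa=\frac1t-\frac1{t_0}\,.
\]
Thus $w$ is analytic in $t$ with values in $C_b([0,\infty))$. So is $\partial_y^2w=-it^2\partial_tw+2gt|w|^2w$, and therefore $w$ is analytic with values in $C_b^2$. It follows that $q$ is classical, and that $q(0,t)=t^{-1/2}w(0,t)$ and $\partial_xq(0,t)=t^{-3/2}\partial_yw(0,t)$ are analytic. We conclude by restricting $q$ to the finite edges.
\finprf

\section{The Focusing Case on a Star Graph}\label{focusing}

In this section $g=-1$. Let ${\cal G}$ be the Gevrey class of functions $h\in C_c^\infty(0,T)$ such that, for some $C_0$,
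\be\label{gevrey}
\|h^{(j)}\|_\infty\le C_0^{j+1}(j!)^{3/2}\,,\qquad j\ge0\,.
\ee
It contains cut-off functions, and it is stable under multiplication by functions which are analytic near the support. Let $H_0$, $H_1$ be any diagonal matrices with entries in ${\cal G}$. Define $P(t,k)$ by \eqref{WP} with $H_0,H_1$ in place of $Q,\partial_xQ$.

\subsection{Spectral analysis}

Let $\mu_1$ and $\mu_2$ solve the $t$-equation in \eqref{Lax}, with $\mu_1=\1$ for $t\ge T$ and $\mu_2=\1$ for $t\le0$. They are entire in $k$, and
\be\label{AB}
\mu_1=\mu_2\,e^{-2ik^2t\Sigma_3}\mat{A^*(k)}{B(k)}{-B^*(k)}{A(k)}e^{2ik^2t\Sigma_3}\,,
\ee
with $A$, $B$ diagonal and entire. Denote block columns by $[\,\cdot\,]_1$ and $[\,\cdot\,]_2$. We recall from \cite{FIS,F} that, as $k\to\infty$,
\be\label{asym}
\begin{aligned}
&([\mu_2]_1,[\mu_1]_2)=\1+O(1/k)\,,\quad A=\1+O(1/k)&&\text{for }\im k^2\ge0\,,\\
&([\mu_1]_1,[\mu_2]_2)=\1+O(1/k)&&\text{for }\im k^2\le0\,.
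\end{aligned}
\ee
These facts concern the $t$-equation alone and do not require the global relation. To move away from $x=0$, we need $B$ to compensate for the growth of $e^{2ikx}$ on the imaginary axis.

\begin{lemma}\label{decay}
There are $c,C>0$ such that $|B(k)|\le Ce^{-c|k|^{4/3}}$ for $|\im k^2|\le1$.
\end{lemma}
\prf
We work on one edge, with $|k|$ large. Let $n=\lfloor c_1|k|^{4/3}\rfloor$ with $c_1$ small, let $\lambda=2C_0\sqrt n$, and put
\[
\|y\|_m=\sum_{j=0}^m\frac{\|y^{(j)}\|_\infty}{\lambda^jj!}\,,\qquad 0\le m\le n\,.
\]
These norms are submultiplicative and $\|y'\|_{m-1}\le\lambda n\|y\|_m$. By \eqref{gevrey}, $\|h\|_n\le2C_0$. Hence $\|P_{11}\|_n\le C$ and $\|P_{12}\|_n+\|P_{21}\|_n\le C|k|$, with $C$ independent of $n$. Define
\[
y_0=0\,,\qquad 4ik^2y_{j+1}=P_{12}+2P_{11}y_j-P_{21}y_j^2-y_j'\,.
\]
All the $y_j$ have compact support in $(0,T)$, and $\|y_1\|_n\le C_1/|k|$. We claim that
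\[
\|y_{j+1}-y_j\|_{n-j}\le2^{-j}C_1/|k|\,,\qquad0\le j\le n\,.
\]
If this holds for indices below $j$, then $y_j$ and $y_{j-1}$ are bounded by $2C_1/|k|$ in $\|\cdot\|_{n-j+1}$, and
\[
\|y_{j+1}-y_j\|_{n-j}\le\frac{C+\lambda n}{4|k|^2}\,\|y_j-y_{j-1}\|_{n-j+1}\,.
\]
Since $\lambda n\le2C_0c_1^{3/2}|k|^2$, the factor is at most $\frac12$ for small $c_1$. This proves the claim.

Let $\Phi_1,\Phi_2$ be the entries of $[\mu_1]_2$, and let $z=\Phi_1-y_n\Phi_2$. Then $z(T)=0$, $z(0)=B(k)$, and
\[
z'=(-4ik^2+P_{11}-y_nP_{21})\,z+4ik^2(y_{n+1}-y_n)\Phi_2\,.
\]
For $|\im k^2|\le1$, the coefficient of $z$ has bounded real part, and Gronwall's inequality gives $|\Phi_2|\le Ce^{C|k|}$. Hence $|B(k)|\le C|k|\,2^{-n}e^{C|k|}$, which implies the lemma.
\finprf

\subsection{Synthesis: the solution generated by the vertex data}

By \eqref{asym}, we can fix $R$ such that $A^{-1}$ exists and is bounded for $|k|\ge R$, $\im k^2\ge0$. Set $G(k)=\1$ for $|k|<R$. For $|k|>R$, set
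\[
G=\mat{\1}{BA^{-1}}{0}{\1}\ \text{ if }\im k^2>0\,,\qquad
G=\mat{\1}{0}{-(BA^{-1})^*}{\1}\ \text{ if }\im k^2<0\,.
\]
For real $x$ and $t$, the matrix $\widehat G=e^{-i\phi\Sigma_3}Ge^{i\phi\Sigma_3}$ satisfies
\be\label{sym}
\widehat G(\bar k)^\dagger=\widehat G(k)^{-1}\,.
\ee
Orient $\Gamma=\RR\cup i\RR\cup\{|k|=R\}$ so that each component of its complement lies entirely on the $+$ side or entirely on the $-$ side. We look for an $\cM_d$-valued function $M(x,t,k)$, analytic off $\Gamma$, such that
\be\label{RH}
M_+=M_-\,\widehat G_-^{-1}\widehat G_+\ \text{ on }\Gamma\,,\qquad M\to\1\ \text{ as }k\to\infty\,.
\ee
As usual, this means that $M-\1$ is the Cauchy integral of an $L^2$ density. No assumption on the zeros of $A$ is needed, since the relevant ones lie inside the circle.

\begin{proposition}\label{sideways}
Problem \eqref{RH} has a unique solution for every $(x,t)\in\RR^2$. The diagonal matrix $Q=2i\lim_{k\to\infty}(kM)_{12}$ is a smooth solution of focusing NLS on $\RR^2$, with $Q(0,t)=H_0(t)$ and $\partial_xQ(0,t)=H_1(t)$.
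\end{proposition}
\prf
On $\RR\cup i\RR$ we have $|e^{\pm2i\phi}|\le e^{2|x||k|}$. By Lemma \ref{decay}, $\widehat G_\pm-\1$ decays faster than any power of $k$ on $\Gamma$, locally uniformly in $(x,t)$. So do its derivatives in $x$, $t$ and $k$. For the latter, use Cauchy's estimates on discs of radius $c/|k|$, where $|A|\le Ce^{C|k|}$.

The factors $\widehat G_\pm$ have determinant one, and they are continuous and piecewise smooth along the boundary of each component of $\CC\setminus\Gamma$. For a jump with such a factorisation, the associated singular integral operator on $L^2(\Gamma)$ is Fredholm of index zero \cite{Z1}. It is thus invertible if the homogeneous problem has only the zero solution.

Let $M$ solve the homogeneous problem. Then $Y=M\widehat G^{-1}$ has no jump, so it is entire. By \eqref{sym},
\[
M(k)M(\bar k)^\dagger=Y(k)Y(\bar k)^\dagger\,.
\]
The left-hand side is a product of two Cauchy integrals of $L^2$ densities, so it is the Cauchy integral of its own jump. The right-hand side shows that this jump is zero. Hence $YY^\dagger=0$ on $\RR$, so $Y=0$ and $M=0$.

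Therefore \eqref{RH} has a unique solution, and it is smooth in $(x,t)$. Write $M=\1+M^{(1)}/k+\dots$. The variables $x,t$ enter the rapidly decaying jump only through conjugation by $e^{-i\phi\Sigma_3}$. The dressing argument \cite{FIS,F} then shows that $M$ satisfies the Lax pair with $W=i[\Sigma_3,M^{(1)}]$. By \eqref{sym} and uniqueness, $M(\bar k)^\dagger=M(k)^{-1}$. So $W^\dagger=-W$, which is the form \eqref{WP} with $g=-1$.

At $x=0$, consider $\mu_2\widehat G$. It has the required jump. By \eqref{AB}, outside the circle it equals $([\mu_2]_1,[\mu_1]_2A^{-1})$ for $\im k^2>0$ and $([\mu_1]_1(A^*)^{-1},[\mu_2]_2)$ for $\im k^2<0$. It is $\1+O(1/k)$ by \eqref{asym}, so it coincides with $M(0,t,k)$. Thus $M(0,t,k)$ solves the $t$-equation both with the data $(H_0,H_1)$ and with the data $(Q,\partial_xQ)|_{x=0}$. Comparing the $(12)$ blocks of $P$ shows that these agree.
\finprf

\subsection{Proof of Theorem \ref{boundary} in case (i)}

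Take the trajectory $q$ of Lemma \ref{analytic}, with $\tau<T$ and vertex data $H_0,H_1$. Choose $\chi\in{\cal G}$ supported in $(0,\tau)$ and equal to $1$ near $\tau/2$. Let $\tilde q$ be the solution which Proposition \ref{sideways} associates with $\chi H_0$ and $\chi H_1$. It satisfies \eqref{vertex} at all times, so its restriction to the finite star is a trajectory.

For $t$ near $\tau/2$, the difference $q^\alpha-\tilde q^\alpha$ vanishes at $x=0$ together with its $x$-derivative. Extended by zero to $x<0$, it satisfies the hypotheses of Lemma \ref{UC}. Hence $q=\tilde q$ at these times. In the same way, $\tilde q=0$ for $t$ near $T$. The function equal to $q$ for $t\le\tau/2$ and to $\tilde q$ for $t\ge\tau/2$ is a trajectory from $q_0$ to $0$.
\finprf

\textit{Remark 1:} For $t\ge\tau/2$, the control on edge $\alpha$ is entry $\alpha$ of $2i\lim(kM(L_\alpha,t,k))_{12}$. The vertex condition need not be integrable in any sense.

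\textit{Remark 2:} The sign of $g$ was used through \eqref{sym}. For $g=1$, a solution can blow up at a finite distance from the vertex, as $1/(x-x_0)$ does. A different construction is needed.

\section{The Defocusing Case with Linearizable Conditions}\label{defocusing}

In this section $g=1$. The transparent vertex unfolds to the line. The Neumann and Dirichlet problems are its even and odd sectors, which are the simplest linearizable initial-boundary conditions in the sense of \cite{C}. Accordingly, let $\cH$ be $H^1(\RR)$ or its even or odd subspace. Let $I=(-L,L)$ with $L=\max L_\alpha$, and let $\cH(I)$ be the space of restrictions to $I$. It is enough to join each element of $\cH(I)$ to $0$ by a solution of \eqref{NLS} in $C([0,T];\cH(I))$.

\subsection{Spectral data}

We recall the inverse scattering method on the line \cite{BC,Z3,DZ}. Let $r$ be a Schwartz function with $\sup|r|<1$, and consider the $2\times2$ problem
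\be\label{RHline}
M_+=M_-\mat{1-|r|^2}{-\bar re^{-2i\phi}}{re^{2i\phi}}{1}\ \text{ on }\RR\,,\qquad M\to\1\ \text{ as }k\to\infty\,.
\ee
Its singular integral operator is invertible on $L^2(\RR)$, and $u=2i\lim(kM)_{12}$ is a solution of \eqref{NLS} which is Schwartz in $x$. The map $r\mapsto u(\cdot,0)$ is a bijection onto the Schwartz class, continuous for the norm of $H^{1,1}=\{h\in H^1:xh\in L^2\}$. Finally, $\sup_x|u(x,t)|\to0$ as $t\to\infty$. Since the conservation laws bound $u$ in $H^2$, this implies
\be\label{disperse}
\|u(t)\|_{H^1(I)}\to0\,,\qquad t\to\infty\,.
\ee
Multiplying $r$ by $e^{i\theta+4i\tau k^2}$ replaces $u(x,t)$ by $e^{-i\theta}u(x,t+\tau)$.

Let $\cC h(k)=\frac1{2\pi i}\int\frac{h(s)}{s-k}ds$. We parametrise $r$ by the off-diagonal entry $b$ of the scattering matrix:
\be\label{rb}
r=b\,e^{-\cC_+\nu}\,,\qquad\nu=\log(1+|b|^2)=-\log(1-|r|^2)\,.
\ee
Here $b$ is an arbitrary Schwartz function, of any size. The change $u(x)\to-u(-x)$ replaces the scattering matrix $S(k)$ by $S(-k)^{-1}$, hence $b(k)$ by $-b(-k)$. So $u$ is even or odd exactly when $b$ is.

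If $b$ is truncated by even cut-offs of growing width, the corresponding $r$ converge in $H^{1,1}$. Therefore \emph{the states with $b\in C_c^\infty$ are dense in $\cH$}.

\subsection{Speeding up the evolution}

\begin{proposition}\label{fast}
Let $u$ be a solution with values in $\cH$ and spectral data $b_u\in C_c^\infty$. Let $t_*>0$ and $\tau>0$. There are $\theta\in\RR$ and Schwartz solutions $v_n$ with values in $\cH$ such that, for both signs,
\[
v_n(\cdot,\pm t_*)\to e^{\mp i\theta}\,u(\cdot,\pm(t_*+\tau))\quad\text{in }C^1(\bar I)\,.
\]
\end{proposition}
\prf
\emph{Choice of the data.} Let $m=1$ in the odd case and $m=0$ otherwise. For $\varepsilon,\gamma\in(0,1]$, let $v$ be the solution with data
\[
b=b_u+\beta\,,\qquad\beta(k)=\varepsilon\,k^me^{t_*k^2-\gamma k^4}\,.
\]
It has the required parity. Fix $R$ with ${\rm supp}\,b_u\subset(-R,R)$. Fix an even smooth $\zeta$ with $0\le\zeta\le1$, equal to $1$ on $[-R,R]$ and supported in $(-R',R')$, where $R'=R+1$. Split $\nu=\nu_0+\nu_1+\nu_2$, where $\nu_0=\zeta\nu$, $\nu_1$ is supported in $k>0$ and $\nu_2$ in $k<0$. For $s>0$,
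\[
\nu_1(s)=\nu_2(-s)=(1-\zeta(s))\log(1+\beta(s)^2)\,.
\]
The integral $\int_0^\infty\nu_1s^{-3}ds$ is continuous in $\gamma$. It tends to $\infty$ as $\gamma\to0$ by monotone convergence, since $\nu_1\sim2t_*s^2$ at infinity when $\gamma=0$. For $\gamma=1$ it tends to $0$ with $\varepsilon$. So for each small $\varepsilon$ we can choose $\gamma\in(0,1)$ such that
\be\label{tune}
\int_0^\infty\nu_1(s)\,\frac{ds}{s^3}=4\pi\tau\,.
\ee
Put $d_j=e^{\cC\nu_j}$ and $E=d_2/d_1$. Then
\be\label{E}
\log E(k)=\frac i\pi\int_0^\infty\frac{s\,\nu_1(s)}{s^2-k^2}\,ds
=i\theta_\varepsilon+\frac{ik^2}{\pi}\int_0^\infty\frac{s^2}{s^2-k^2}\,\nu_1(s)\frac{ds}{s^3}\,,
\ee
where $\theta_\varepsilon=\frac1\pi\int_0^\infty\nu_1\,ds/s$. We let $\varepsilon\to0$ along a sequence for which $e^{i\theta_\varepsilon}$ has a limit $e^{i\theta}$.

The first expression in \eqref{E} gives
\be\label{Ebound}
|E|\le1\ \text{ for }\im k^2>0\,,\qquad|E|\ge1\ \text{ for }\im k^2<0\,.
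\ee
Since $\nu_1\to0$ locally uniformly, the mass in \eqref{tune} escapes to infinity. The second expression then gives
\be\label{Elim}
E(k)\to e^{i\theta+4i\tau k^2}\quad\text{uniformly on }{\rm supp}\,b_u\,.
\ee
Also, $\nu_0\to\log(1+|b_u|^2)$ in $C^1$, with fixed compact support. Hence $d_0^{\pm1}$ are uniformly bounded, and $b/d_{0+}$ converges uniformly on $[-R',R']$ to the reflection coefficient $r_u$ of $u$.

\emph{The time $t=t_*$.} Let $M$ solve \eqref{RHline} for $v$, and let $\sigma_3={\rm diag}(1,-1)$. The matrix $Md_2^{\sigma_3}$ has the jump
\[
V=\mat{e^{\nu_2-\nu}}{-\bar\varrho e^{-2i\phi}}{\varrho e^{2i\phi}}{e^{-\nu_2}},\qquad
\varrho=r\,d_{2+}d_{2-}=\frac{b}{d_{0+}}\,\frac{d_{2-}}{d_{1+}}\,.
\]
Off the real axis, define
\[
\rho=\frac{\beta E}{d_0}\,,\qquad{\cal L}=\mat{1}{0}{\rho e^{2i\phi}}{1},\qquad{\cal U}=\mat{1}{-\rho^*e^{-2i\phi}}{0}{1}.
\]
For $k>R'$ we have $\nu_2=0$ and $\varrho=\rho_+$, so $V={\cal U}_-{\cal L}_+$. For $k<-R'$ we have $\nu_2=\nu$ and $\varrho=\rho_-$, so $V={\cal L}_-{\cal U}_+$.

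The four rays $\pm(R'+e^{\pm i\pi/12}\RR^+)$ bound, together with the real axis, one thin sector in each quadrant. Multiply $Md_2^{\sigma_3}$ on the right by ${\cal L}^{-1}$, ${\cal U}^{-1}$, ${\cal L}$, ${\cal U}$ in the sectors of the first, second, third and fourth quadrant respectively. In these sectors $\re k^4\ge|k|^4/2$, so for fixed $\varepsilon$ the factors tend rapidly to $\1$ at infinity. We obtain an equivalent problem, with the same reconstruction formula for $v$. Its contour $\Gamma'$ consists of $[-R',R']$ and the four rays, and does not depend on $\varepsilon$.

On the rays $k=\pm(R'+se^{i\pi/12})$ we have $\im k^2\ge s^2/2$ and $|e^{-\gamma k^4}|\le1$. By \eqref{Ebound}, for $x\in\bar I$,
\[
|\rho e^{2i\phi}|\le C\varepsilon\,(R'+s)\,e^{t_*(R'+s)^2+2Ls-2t_*s^2}\le C'\varepsilon\,e^{-t_*s^2/2}\,,
\]
with $C'$ independent of $\varepsilon$. The same bound holds for $\rho^*e^{-2i\phi}$ on the conjugate rays.

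On $[-R',R']$, $V$ converges uniformly to the jump \eqref{RHline} with reflection coefficient $r_ue^{i\theta+4i\tau k^2}$. On ${\rm supp}\,b_u$ this follows from \eqref{Elim}, and elsewhere from $|\varrho|\le|\beta|\le C\varepsilon$.

Thus the jump $J$ on $\Gamma'$ converges, in the sense that $J-\1$ and $\partial_xJ$ converge in $L^1\cap L^\infty(\Gamma')$ uniformly for $x\in\bar I$. Now, with Cauchy integrals taken over $\Gamma'$,
\[
v=-\frac1\pi\int_{\Gamma'}\big(Z(J-\1)\big)_{12}\,dk\,,\qquad\text{where}\quad Z=\1+\cC_-\big(Z(J-\1)\big)\,.
\]
The limiting operator in the equation for $Z$ is invertible, because it is that of \eqref{RHline} up to pieces of contour on which the jump is $\1$. Its inverse is continuous in $x$, hence bounded on $\bar I$. By the resolvent identity, $Z-\1$ and $\partial_xZ$ converge in $L^2(\Gamma')$, uniformly in $x$. So $v(\cdot,t_*)\to e^{-i\theta}u(\cdot,t_*+\tau)$ in $C^1(\bar I)$.

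\emph{The time $t=-t_*$.} Use $Md_1^{\sigma_3}$ instead. This exchanges the indices $1$ and $2$, so that $\rho=\beta/(Ed_0)$, with $V={\cal L}_-{\cal U}_+$ for $k>R'$ and $V={\cal U}_-{\cal L}_+$ for $k<-R'$. The factor ${\cal L}$ is now continued into the second and fourth quadrants. There $|1/E|\le1$ by \eqref{Ebound}, and $|e^{-4ik^2t_*}|\le e^{-2t_*s^2}$ on the rays. The same estimates apply, and the limiting reflection coefficient is $r_ue^{-i\theta-4i\tau k^2}$.
\finprf

\textit{Remark 3:} The term $\beta$ describes two intense, fast wave packets which cross $I$ in opposite directions. The solution $v$ is very large in between, but it exists globally and we never need to estimate it for $|t|<t_*$.

\subsection{Proof of Theorem \ref{boundary} in case (ii)}

The errors in Proposition \ref{fast} are removed by the following local result, proved in Appendix \ref{AppB}.

\begin{lemma}\label{open}
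Let $T'>0$ and let $v\in C([0,T'];\cH)$ solve \eqref{NLS} on the line. The states which can be reached from $v(0)|_I$ in time $T'$ contain a neighbourhood of $v(T')|_I$ in $\cH(I)$.
\end{lemma}

Extend $q_0$ to an element of $\cH$, and recall that defocusing NLS is globally well posed there. By Lemma \ref{open}, there is a nonempty open set ${\cal O}\subset\cH(I)$ of states which can be reached from $q_0$ in time $T/3$. By the same lemma for $v=0$ and time reversal, there is an open ball ${\cal B}$ centred at $0$ whose elements can be steered to $0$ in time $T/3$.

By density, choose a solution $u$ with $b_u\in C_c^\infty$ and $u(0)|_I\in{\cal O}$. Put $t_*=T/6$. By \eqref{disperse}, choose $\tau>0$ with $u(2t_*+2\tau)|_I\in{\cal B}$. Proposition \ref{fast}, applied to $u(x,t+t_*+\tau)$, gives
\[
e^{-i\theta}v_n(-t_*)\to u(0)\,,\qquad e^{-i\theta}v_n(t_*)\to e^{-2i\theta}u(2t_*+2\tau)\qquad\text{in }\cH(I)\,.
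\]
For large $n$, the solution $e^{-i\theta}v_n$ therefore joins a point of ${\cal O}$ to a point of ${\cal B}$ in time $T/3$. The three pieces together join $q_0$ to $0$ in time $T$.
\finprf

\section{From Boundary Control to Internal Control}\label{inside}

We first remove the high frequencies, using a lemma proved in Appendix \ref{AppC}.

\begin{lemma}\label{trig}
In the setting of Theorem \ref{internal}, any $u_0\in L^2(\Omega)$ can be steered to some trigonometric polynomial, in any time $T'>0$, by an $L^2$ force supported in $\omega$.
\end{lemma}

We now prove Theorem \ref{internal}. Apply the lemma with $T'=T/3$ to $u_0$ and, after time reversal, to $u_1$. Since $T$ is arbitrary, this reduces the problem to trigonometric polynomials $u_0,u_1$ satisfying the boundary conditions.

Cut $\Omega$ at an interior point $x_0\in\omega$. A circle becomes an interval controlled at both ends. An interval becomes two intervals, each controlled at one end. For both signs of $g$, Theorem \ref{boundary} gives a trajectory $q$ from $u_0$ to $u_1$ on each piece. Take $\chi\in C_c^\infty(\omega)$ equal to $1$ near $x_0$, and put
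\[
u=(1-\chi)\,q+\chi\Big(\big(1-\tfrac tT\big)u_0+\tfrac tT\,u_1\Big)\,.
\]
Then $u\in C([0,T];H^1(\Omega))$ goes from $u_0$ to $u_1$ and equals $q$ outside ${\rm supp}\,\chi$. Define $f$ by \eqref{forced}. It is supported in ${\rm supp}\,\chi$. Once the equation for $q$ is used, it contains no derivative of $q$ other than $\partial_xq$. Hence $f\in C([0,T];L^2)$.
\finprf

\section{Comparison with previous results}\label{compare}

\subsection{Controllability of NLS}

The closest result is due to Laurent \cite{L1}. In the setting of Theorem \ref{internal}, he proved that states of norm at most $R$ can be joined in a time depending on $R$. His strategy of stabilisation followed by local control was used on surfaces in \cite{DGL}. Rosier and Zhang allow any time, for states which are small \cite{RZ1} or close to a given smooth trajectory \cite{RZ2}. Theorem \ref{internal} removes both restrictions. It does not follow from these results by scaling, which preserves the ratio of the time to the square of the length.

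The large-data results in short time that we know of are approximate, and their controls act on the whole domain. They use additive forcing of a few modes \cite{S} or multiplicative potentials \cite{DN}, or they control the density and momentum in the semiclassical limit \cite{CXZ}. Here the target is reached exactly and the control is localised.

\subsection{Origin of the methods}

The scheme of smoothing, cutting off in a Gevrey class and solving in the $x$ direction is known for the linear Schr\"odinger equation \cite{LT,MRR}. Nonlinear versions exist for heat equations with small data \cite{GL,LR}, where smallness guarantees that the solution extends across the whole interval. Proposition \ref{sideways} replaces smallness by integrability. It combines the matrix setting of \cite{C}, the spectral analysis of the $t$-equation in \cite{FIS}, and Zhou's auxiliary circle and vanishing argument \cite{Z1,Z2}. The unified transform was applied to a linear control problem in \cite{KO}. Control is not considered in \cite{C}.

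Lemma \ref{analytic} is a version for graphs of the analytic smoothing effect \cite{HK}, proved with the parameter trick of \cite{A}. The contour deformation in Proposition \ref{fast} is that of the Deift-Zhou method \cite{DZ}. The new point is the choice of $\beta$, for which the usual scalar conjugation converges to a translation in time. The use of a large auxiliary solution is in the spirit of Coron's return method \cite{Co}. The appendices adapt standard arguments, from \cite{SS}, \cite{RZ2} and \cite{DGL,L1} respectively.

\section*{Conclusions}

The cubic NLS equation on an interval or a circle is globally and exactly controllable in arbitrarily small time, for both signs. In the focusing case, the matrix formulation separates the integrable dynamics on the edges from the coupling at the vertex, and this gives the same conclusion on every star graph controlled at its outer ends.

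Two questions are not settled here. For $g=1$ we have only treated vertices which unfold to the line, so the defocusing Kirchhoff star with three edges, for instance, is not covered. We also give no estimate of the size of the controls as $T\to0$.

\section*{Appendix}
\appendix

\section{Proof of Lemma \ref{UC}}\label{AppA}

Fix $t_0\in(t_1,t_2)$. Let $\xi(t)=L+1-c(t-t_0)^2$ and $y=\xi(t)-x$. Choose $c$ so large that, on the set $\{x\ge0,\ y\ge1\}$, $t$ stays in a compact subset of $(t_1,t_2)$. Put ${\cal P}=i\partial_t+\partial_x^2$ and $\varphi=\lambda y^2/2$. Then $e^\varphi{\cal P}e^{-\varphi}={\cal S}+{\cal A}$, where
\[
{\cal S}=i\partial_t+\partial_x^2+\varphi_x^2\,,\qquad{\cal A}=-i\varphi_t-2\varphi_x\partial_x-\varphi_{xx}
\]
are symmetric and antisymmetric respectively. A direct computation gives
\[
[{\cal S},{\cal A}]=\lambda(2i\partial_x+\xi')^2+4\lambda^3y^2-2c\lambda y\,.
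\]
For $\lambda\ge\sqrt c$ and smooth $w$ with compact support in $\{y>1\}$, it follows that
\[
\lambda^3\|e^\varphi w\|_{L^2}^2\le\|e^\varphi{\cal P}w\|_{L^2}^2\,.
\]
By mollification, smoothness can be replaced by $w,{\cal P}w\in L^2$.

Take $w=\chi(y)z$, where $\chi=0$ for $y\le1+\epsilon$ and $\chi=1$ for $y\ge1+2\epsilon$. For large $\lambda$, the term $\chi{\cal P}z$ is absorbed by the left-hand side. The commutator $[{\cal P},\chi]z$ is in $L^2$ and is supported in $\{1\le y\le1+2\epsilon\}$. Letting $\lambda\to\infty$ gives $z=0$ for $y>1+2\epsilon$. In particular $z(x,t_0)=0$ for $x<L-2\epsilon$, and $\epsilon>0$ is arbitrary.
\finprf

\section{Proof of Lemma \ref{open}}\label{AppB}

Let $\eta$ be real, smooth and even, with $\eta=0$ on $I$ and $\eta=1$ for $|x|\ge L+1$. For small $f\in L^2(0,T';\cH)$, let $v_f$ solve NLS on the line with right-hand side $\eta f$ and initial state $v(0)$. It solves \eqref{NLS} on $I$.

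Since $H^1$ is an algebra, $f\mapsto v_f(T')$ is a $C^1$ map of real Hilbert spaces. Its derivative at $0$ is $f\mapsto z(T')$, where
\[
i\partial_tz+\partial_x^2z-\cV z=\eta f\,,\qquad z(0)=0\,,\qquad\cV z=4g|v|^2z+2gv^2\bar z\,.
\]
Restriction to $I$ is an open map, so by the submersion theorem it is enough to show that this derivative is onto. It commutes with $x\to-x$ when $v$ has a parity, so we may work in all of $H^1(\RR)$.

The operator $\cV(t)$ is bounded on $H^s$ for $|s|\le1$, uniformly in $t$. The equation
\be\label{adj}
i\partial_tp+\partial_x^2p=\cV p
\ee
is thus well posed in these spaces, in both time directions. As $\cV$ is symmetric for the real scalar product,
\be\label{dual}
\re\langle iz(T'),p(T')\rangle=\int_0^{T'}\re\langle f,\eta p\rangle\,dt\,.
\ee
Surjectivity therefore follows from the inequality
\be\label{obs}
\|p(T')\|_{H^{-1}}\le C\|\eta p\|_{L^2(0,T';H^{-1})}\,.
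\ee

The local smoothing estimate for $e^{it\partial_x^2}$ \cite{CS} and Duhamel's formula give
\be\label{kato}
\|(1-\eta)p\|_{L^2(0,T';H^{s+1/2})}\le C\|p(T')\|_{H^s}\,,\qquad|s|\le1\,.
\ee
Suppose \eqref{obs} fails, so that $\|p_n(T')\|_{H^{-1}}=1$ and $\eta p_n\to0$ in $L^2H^{-1}$ for some solutions $p_n$. By \eqref{kato} and the Aubin-Lions lemma, a subsequence of $(1-\eta)p_n$ converges in $L^2H^{-1}$. Then $p_n$ converges in that space, and by well-posedness in $C([0,T'];H^{-1})$. The limit is a nonzero solution $p$ with $\eta p=0$.

Since $p=(1-\eta)p$, estimate \eqref{kato} improves its regularity by half a derivative at almost every time, hence at every time. After four such steps, $p\in C([0,T'];H^1)$. It vanishes for $x<-L-1$, so $p=0$ by Lemma \ref{UC}. This is a contradiction.
\finprf

\section{Proof of Lemma \ref{trig}}\label{AppC}

We work on the circle. When there is a parity, we symmetrise $\omega$ and argue as in Appendix \ref{AppB}. Let $\eta$ be real, smooth, supported in $\omega$, even if required, and such that $\eta^2$ has mean $1$. Let $v_f$ be the solution with initial state $u_0$ and force $\eta f$, and put $v=v_0$. Let $\pi_n$ be the projection on the Fourier modes of index larger than $n$ in modulus.

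It is enough to show that, for some $n$, the map $f\mapsto\pi_nv_f(T')$ is a submersion at $0$. Its image then contains an open subset of $\pi_nL^2$, hence a trigonometric polynomial. The corresponding $v_f(T')$ is a trigonometric polynomial too.

By the $L^4$ estimate of \cite{B}, equation \eqref{adj} is well posed in $C([0,T'];L^2)\cap L^4$ from any initial time. If the claim fails for all $n$, then by \eqref{dual} there are solutions $p_n$ with
\[
p_n(T')\in\pi_nL^2\,,\qquad\|p_n(T')\|_{L^2}=1\,,\qquad\|\eta p_n\|_{L^2_{x,t}}\to0\,.
\]
They satisfy $C^{-1}\le\|p_n(t)\|_{L^2}\le C$, and $p_n(t)\rightharpoonup0$ for each $t$. The functions $F_n=\cV p_n$ are bounded in $L^{4/3}_{x,t}$.

Let $K$ be $\partial_x^{-1}$ on functions of mean zero and $0$ on constants. Let $\psi$ be real and periodic with $\psi'=1-\eta^2$. The following identity is obtained by integration by parts, and justified by Fourier truncation:
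\[
i\frac{d}{dt}\int\psi\,(Kp_n)\,\bar p_n=\int\Big[2\psi'(\partial_xKp_n)\bar p_n+\psi''(Kp_n)\bar p_n-F_nK(\psi\bar p_n)-\psi(Kp_n)\bar F_n\Big]\,.
\]
The operator $K$ is compact from $L^2$ to $L^\infty$. So $Kp_n$ and $K(\psi\bar p_n)$ tend to $0$ uniformly in $x$ for each $t$, and in $L^4_{x,t}$ by dominated convergence. Also, $\partial_xKp_n$ is $p_n$ minus its mean, and this mean tends to $0$.

Integrating the identity in time gives $\iint(1-\eta^2)|p_n|^2\to0$. Hence $\iint|p_n|^2\to0$, which contradicts the lower bound on $\|p_n(t)\|_{L^2}$.
\finprf

\end{document}
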